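\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\co}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\kt}{{\widetilde k}}
\newcommand{\Ft}{{\widetilde F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\fr}{\operatorname{Fr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
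\newtheorem{cond}[thm]{Condition}

\begin{document}

\title[Mean value theorems in arbitrary degree]
{The mean value of class number times regulator for number fields of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge3$ and let $\kt$ be a quadratic field. We order the $S_n$-fields $F$ by the length of their shortest irrational integer and find, with a power saving error term, the mean value of class number times regulator of $F$ and of $F\kt$. For the ordering by discriminant we prove the density theorem predicted by the local mass formulae, within a thin family of fields having a short integer. We also find all complex moments of the normalized class number times regulator in an arbitrary polynomial family of orders. All the results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

We write $\co_F$, $\Delta_F$, $h_F$ and $R_F$ for the ring of integers, discriminant, class number and regulator of a number field $F$. Fix an integer $n\ge3$ and a quadratic field $\kt$. An \emph{$S_n$-field} is a field $F$ of degree $n$, taken up to isomorphism, whose Galois closure has group $S_n$. For such a field we put $\Ft=F\kt$ and
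\[
\lambda(F)=\min_{\alpha\in\co_F\setminus\Z}\|\alpha\|,\qquad
\|\alpha\|^2=\sum_{\tau:F\to\C}\Bigl|\tau\alpha-\frac{\operatorname{Tr}\alpha}n\Bigr|^2 .
\]
For a quadratic field the same definition gives $|\Delta_F|=2\lambda(F)^2$, so ordering by $\lambda(F)$ and ordering by $|\Delta_F|$ both extend the usual ordering of quadratic fields. For quadratic $F$, Goldfeld and Hoffstein \cite{GH} found the mean value of $h_FR_F$, and Kable and Yukie \cite{KY} found that of $h_\Ft R_\Ft$. We shall prove analogues of both theorems in every degree.

The general statements are Theorem \ref{main} and Corollaries \ref{cor1} and \ref{cor2}. They allow any signature, complex moments and finitely many local conditions. Here we give only the first moments for totally real fields, and $\sum'$ denotes a sum over totally real $S_n$-fields.

If $A$ is an \'etale $\Q_p$-algebra, let $\ell(A)=\prod_{\mathfrak m}(1-\#(\co_A/\mathfrak m)^{-1})^{-1}$, the product being over the maximal ideals of its maximal order $\co_A$. With $A$ running over the algebras of degree $n$, and $[T^n]$ denoting the coefficient of $T^n$, put
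\begin{align*}
Z'_p&=(1-p^{-1})\sum_A\frac{|\Delta_A|_p\,\ell(A)}{\#\aut A}\int_{\co_A}[\co_A:\Z_p[x]]^{-2}\,dx,\\
E'_p&=(1-p^{-1})^2\,[T^n]\prod_{e\ge1}\prod_{j\ge e-1}(1-p^{-j}T^e)^{-1}.
\end{align*}
Also put
\[
c_n=\frac{\sqrt n\,\pi^{(n-1)/2}\prod_{j=1}^{n-1}j!}{2^{n(n+1)/2}\,\Gamma(\frac{n^2+1}2)\,\zeta(n^2-1)},\qquad
c_n'=\frac{\sqrt n\,\pi^{(n-1)/2}}{2^{n+1}\,n!\,\Gamma(\frac{n+1}2)\,\zeta(n-1)} .
\]
Each of the following theorems holds for some $\delta>0$.

\begin{thm}\label{t1}
We have
\[
\sideset{}{'}\sum_{\lambda(F)\le Y}h_FR_F=c_n\prod_pZ_p'\cdot Y^{n^2-1}+O(Y^{n^2-1-\delta}).
\]
\end{thm}

\begin{thm}\label{t2}
There is a constant $c(n,\kt)>0$ such that
\[
\sideset{}{'}\sum_{\lambda(F)\le Y}h_\Ft R_\Ft=c(n,\kt)\,Y^{(n-1)(3n+2)/2}\,(1+O(Y^{-\delta})).
\]
If $n$ is odd and $\kt$ is imaginary, then for some $c^-(n,\kt)>0$ the relative class numbers satisfy
\[
\sideset{}{'}\sum_{\lambda(F)\le Y}h_\Ft/h_F=c^-(n,\kt)\,Y^{n^2-1}\,(1+O(Y^{-\delta})).
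\]
\end{thm}

\begin{thm}\label{t3}
Let $X,Y\to\infty$ with $YX^{-1/n(n-1)}\to\infty$ and $YX^{-1/n(n-1)}\le X^\delta$. Then
\[
\sideset{}{'}\sum_{\Delta_F\le X,\ \lambda(F)\le Y}h_FR_F\sim c_n'\prod_pE_p'\cdot XY^{n-1}.
\]
\end{thm}

These rest on a mean value theorem for orders which places no restriction on the Galois group. For an order $\co$ with $e(\co)$ roots of unity, put
\[
\kappa(\co)=\frac{2^{r_1}(2\pi)^{r_2}h(\co)R(\co)}{e(\co)\,|\Delta(\co)|^{1/2}},\qquad
\kappa_p(\co)=(1-p^{-1})\prod_{\mathfrak m\ni p}\bigl(1-\#(\co/\mathfrak m)^{-1}\bigr)^{-1}.
\]
The second definition makes sense for any ring which is finite over $\Z$.

\begin{thm}\label{t4}
Let $g_1,\dots,g_J\in\Z[t_1,\dots,t_r,x]$ be distinct irreducible polynomials, monic in $x$, and let $z_1,\dots,z_J\in\C$. Put $\co_{j,t}=\Z[x]/(g_j(t,x))$. Then
\[
\sum_t\prod_j\kappa(\co_{j,t})^{z_j}
=(2Y)^r\prod_p\Bigl(p^{-r}\sum_{t\bmod p}\prod_j\kappa_p(\co_{j,t})^{z_j}\Bigr)+O(Y^{r-\delta}).
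\]
On the left, $t$ runs over the points of $\Z^r\cap[-Y,Y]^r$ at which all the $g_j(t,x)$ are irreducible.
\end{thm}

The subject begins with Gauss's formulae for the mean value of class numbers of quadratic orders. Datskovsky \cite{Dat} obtained the theorem for quadratic fields from the zeta function of a prehomogeneous vector space, by the filtering process of Datskovsky and Wright \cite{DW}. The same method was used in \cite{KY} and by Taniguchi \cite{Tan}. The spaces of Wright and Yukie \cite{WY}, however, parametrize fields of degree at most five. As a step towards higher degree, Matz \cite{Matz} introduced zeta functions for the adjoint representation of $\operatorname{GL}(n)$, which lead to the ordering by $\lambda(F)$. For totally real cubic fields she obtained upper and lower bounds for the sum of the residues of the Dedekind zeta functions. Corollary \ref{cor1} replaces these bounds by an asymptotic formula and does so for all $n$. The order of magnitude of the unweighted count is due to Bhargava, Shankar and Wang \cite{BSW}. For a closely related ordering see \cite{AGL}.

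Without the weight $h_FR_F$, the Euler product in Theorem \ref{t3} becomes the one in Bhargava's conjecture \cite{Bha} on the number of $S_n$-fields (see Corollary \ref{cor2}). Shankar and Tsimerman \cite{ST} derived that conjecture from an equidistribution hypothesis for polynomials of given index, and proved what they needed for $n=3$. We use their decomposition by the index, in a range where the hypothesis can be proved for all $n$ with the class number weights present.

We fall well short of a density theorem for all $S_n$-fields ordered by discriminant. A typical field is expected to have $\lambda(F)\asymp|\Delta_F|^{1/(2n-2)}$, and the sum in Theorem \ref{t3} has only $O(X^{1/2+1/n+(n-1)\delta})$ terms. Apart from the second part of Theorem \ref{t2}, we do not separate the class number from the regulator. Our exponents $\delta$ are small and the implied constants are ineffective.

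The proof has three steps:
\begin{itemize}
\item[(1)] Find the mean value over orders, uniformly in congruence classes.
\item[(2)] Filter out the polynomials of a given index.
\item[(3)] Estimate the local zeta functions and find the local densities.
\end{itemize}
Step (1) takes the place of the principal part of a global zeta function. Its plan, to approximate values at $s=1$ by short sums outside a small exceptional set, is a familiar one (see \cite{CK}, for example). To avoid Artin's conjecture we follow the approach of Lemke Oliver, Thorner and Zaman \cite{LTZ} and use an induction theorem of Lemke Oliver and Smith \cite{LS}. Step (2) depends on the tail estimate of \cite{BSW}.

The paper is arranged as follows. Section \ref{notation} fixes notation and section \ref{space} reviews the space of monic polynomials. Sections \ref{prelim} and \ref{filter} carry out steps (1) and (2), subject to two conditions. The mean value theorem is stated and proved in section \ref{final}. The two conditions are verified in sections \ref{local}--\ref{zeros}, and the local densities are evaluated in section \ref{local}.

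\section{Notation}\label{notation}

The letter $p$ denotes a prime, and products over primes are taken in increasing order. We write $\ep$ for an arbitrarily small positive number and $\delta$ for a sufficiently small one, which may decrease from line to line. Implied constants may depend on $\ep$ and on the fixed data. They never depend on $X$, $Y$, a modulus, an index or a prime. We put
\[
d=n(n-1)/2,\qquad \nu=d+n-1 .
\]
The Haar measures on $\Z_p^n$ and on $\co_A$ have total mass $1$. The mean of a periodic function $w$ on $\Z^r$ is denoted by $\langle w\rangle$. We define $\ell(R)$ for any finite $\Z_p$-algebra $R$ by the same product over maximal ideals as before, so that $\ell(A)=\ell(\co_A)$.

Let $\kappa_F=\kappa(\co_F)$. The class number formula for orders \cite{JP} and Mertens' theorem give $\kappa(\co)=\prod_p\kappa_p(\co)$. In bounded degree $\kappa_p(\co)^{\pm1}=1+O(p^{-1})$. So the Brauer--Siegel theorem for fields of fixed degree \cite{Bra} implies that
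\begin{equation}\label{bs}
\kappa(\co)^{\pm1}\ll|\Delta(\co)|^\ep .
\end{equation}

Given positive integers $b_1,\dots,b_r$ with sum $b$, let
\[
\cB(Y)=\{t\in\R^r\mid |t_i|\le Y^{b_i}\text{ for all }i\}.
\]
A \emph{region} is a member of a fixed semialgebraic family of subsets of $\R^r$. By Davenport's lemma \cite{Dav}, if $\cR\subseteq\cB(Y)$ is a region, $a\in\Z^r$ and $q\le Y$, then
\begin{equation}\label{dav}
\#\{t\in\cR\cap\Z^r\mid t\equiv a\ (q)\}=q^{-r}\vol\cR+O(q^{1-r}Y^{b-1}).
\end{equation}

\section{A review of the space of monic polynomials}\label{space}

Let $V$ be the space of polynomials $f=x^n+a_1x^{n-1}+\dots+a_n$, and let $P(f)$ be the discriminant. On $V$ we always take $b_i=i$, so that $b=\nu+1$. Let $L$ be the set of $f\in V_\Z$ with Galois group $S_n$. For $f\in L$ put $F_f=\Q[x]/(f)$ and let $i(f)$ be the index of $\Z[x]/(f)$ in $\co_{F_f}$. Then
\[
P(f)=i(f)^2\Delta_{F_f}.
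\]
An $S_n$-field has no non-trivial automorphism and no proper subfield other than $\Q$. Therefore $L$ is in bijection with the set of pairs $(F,\alpha)$ with $\alpha\in\co_F\setminus\Z$.

For $f\in V_{\Z_p}$ with $P(f)\ne0$ we similarly define the algebra $A_f=\Q_p[x]/(f)$ and the index $i_p(f)$. Fix an integer $c=c(n)$ such that $\ord_p\Delta_A\le c$ for all $p$ and all \'etale algebras $A$ of degree $n$.

\begin{lem}\label{const}
\begin{itemize}
\item[(1)] The condition $i_p(f)>1$ depends only on $f$ modulo $p^2$ and defines a set of measure $p^{-2}$.
\item[(2)] The conditions $A_f\cong A$ and $i_p(f)=p^j$ define a union of residue classes modulo $p^{4j+2c+1}$.
\end{itemize}
\end{lem}

\begin{proof}
Part (1) is Dedekind's criterion together with a computation of Lenstra \cite[Proposition 3.5]{ABZ}.

For (2), put $l=\ord_pP(f)\le2j+c$ and $R=\Z_p[x]/(f)=\Z_p[\theta]$. Then $p^l\in f'(\theta)R$. Suppose that $g\equiv f\ (p^{2l+1})$. Then $g'(\theta)$ is a unit multiple of $f'(\theta)$, and $g(\theta)=pg'(\theta)^2y_0$ for some $y_0\in R$. Taylor's formula gives
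\[
g(\theta+pg'(\theta)y)=pg'(\theta)^2(y_0+y+ph(y))
\]
with $h\in R[y]$. The last factor has a zero in $R$ by the contraction principle. So $g$ has a root congruent to $\theta$ modulo $pR$. This root generates $R$ by Nakayama's lemma, whence $\Z_p[x]/(g)\cong R$.
\end{proof}

Write $f_x$ for the characteristic polynomial of an element $x$ of an \'etale algebra, and put $P(x)=P(f_x)$. The Jacobian of $x\mapsto f_x$ is a Vandermonde determinant. This gives (see \cite[\S2.3]{ST})
\begin{equation}\label{jacp}
\int_{V_{\Z_p}}\varphi(f)\,df=\sum_A\frac{|\Delta_A|_p}{\#\aut A}\int_{\co_A}\frac{\varphi(f_x)}{i_p(f_x)}\,dx .
\end{equation}

We fix a signature $(r_1,r_2)$ and give $A_\infty=\R^{r_1}\times\C^{r_2}$ the Euclidean structure $\sum_\tau|\tau x|^2$. Let $A^0_\infty$ be the subspace of trace zero. The map $x\mapsto f_x$ has Jacobian $|P(x)|^{1/2}$, and where $P\ne0$ it has degree $a_\infty=2^{r_2}r_1!\,r_2!$ over its image. Hence, for an $\aut A_\infty$-invariant set $U\subseteq A_\infty^0$,
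\begin{equation}\label{jacinf}
\vol\{f_{x+y}\mid x\in U,\ 0\le y<T\}=\frac{\sqrt n\,T}{a_\infty}\int_U|P(x)|^{1/2}\,dx .
\end{equation}

\begin{thm}[Bhargava--Shankar--Wang]\label{tail}
The number of $f\in V_\Z\cap\cB(Y)$ such that $e^2\mid P(f)$ for some squarefree $e>T$ is $O(Y^{b+\ep}(T^{-1/2}+Y^{-1/5}))$.
\end{thm}

This follows from \cite[Theorem 1.5]{BSW}, since either the strongly or the weakly dividing part of $e$, in the terminology used there, exceeds $T^{1/2}$.

\section{A preliminary mean value theorem}\label{prelim}

Let $g\in\Z[t_1,\dots,t_r,x]$ be monic in $x$, with discriminant $D(t)\ne0$. Let $\Omega$ be its splitting field over $\Q(t)$, and let $k_0\subset\overline\Q$ be the field of constants of $\Omega$. Put
\[
G=\gal(\Omega/\Q(t)),\qquad N=\gal(\Omega/k_0(t)).
\]
The normalization of $\Z[t,D^{-1}]$ in $\Omega$ is an \'etale $G$-cover. So each $t\in\Z^r$ with $D(t)\ne0$ determines a conjugacy class of homomorphisms $\rho_t:\gal(\overline\Q/\Q)\to G$, unramified outside $D(t)$. We choose $\rho_t$ so that it induces the natural map to $G/N=\gal(k_0/\Q)$. We call $t$ \emph{generic} if $D(t)\ne0$ and $\rho_t$ is surjective.

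For $p\nmid D(t)$, the Frobenius class $\fr_{p,t}\subseteq G$ depends only on $t$ modulo $p$. If $\gamma N$ is a Frobenius element at $p$ for $k_0$ and $\psi$ is a fixed class function, then
\begin{equation}\label{cheb}
p^{-r}\sum_{\substack{t\bmod p\\ p\nmid D(t)}}\psi(\fr_{p,t})=\frac1{\#N}\sum_{\gamma'\in\gamma N}\psi(\gamma')+O(p^{-1/2}).
\end{equation}
This is the Chebotarev theorem for varieties over finite fields (see \cite[\S9.7]{KS}). We call a class function \emph{balanced} if its sum over every coset of $N$ is zero.

\begin{defn}\label{adm}
A system of functions $w_p:(\Z/p\Z)^r\to\C^\times$ is \emph{admissible} if
\begin{itemize}
\item[(1)] $w_p(t)^{\pm1}=1+O(p^{-1})$ for all $t$,
\item[(2)] $w_p(t)=1+\phi(\fr_{p,t})p^{-1}+O(p^{-2})$ for $p\nmid D(t)$, where $\phi$ is a fixed balanced class function,
\item[(3)] $\prod_pw_p(t)\ll Y^\ep$ for generic $t\in\cB(Y)$.
\end{itemize}
\end{defn}

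For generic $t$ the series $\sum_p\phi(\fr_{p,t})/p$ converges, by Mertens' theorem for the Chebotarev classes, and so the product in (3) converges. By \eqref{cheb},
\begin{equation}\label{meanw}
\langle w_p\rangle=1+O(p^{-3/2}).
\end{equation}
The following condition will be verified in section \ref{zeros}.

\begin{cond}\label{c1}
For each balanced $\phi$ there exists $\eta\in(0,1/4)$ with the following property. For all but $O(Y^{b-1/8})$ points $t\in\Z^r\cap\cB(Y)$, the point $t$ is generic, and
\[
\Phi_t(s)=\sum_{p\nmid D(t)}\phi(\fr_{p,t})p^{-s}
\]
continues holomorphically to $\re s\ge1-\eta$, $|\im s|\le Y/2$, and is uniformly $o(\log Y)$ there.
\end{cond}

\begin{thm}\label{pre}
Let $(w_p)$ be admissible. For every region $\cR\subseteq\cB(Y)$, every $q\ge1$ and every $a\in\Z^r$,
\[
\sum_{\substack{t\in\cR\ \mathrm{generic}\\ t\equiv a\ (q)}}\ \prod_{p\nmid q}w_p(t)
=\frac{\vol\cR}{q^r}\prod_{p\nmid q}\langle w_p\rangle+O(qY^{b-\delta}).
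\]
\end{thm}

\begin{proof}
Each summand is $O((qY)^\ep)$, so we may assume that $q\le Y^{1/4}$. Put $c_m(t)=\prod_{p\mid m}(w_p(t)-1)$ if $m$ is squarefree and prime to $q$, and $c_m(t)=0$ otherwise. Then
\[
c_m(t)\ll m^{\ep-1},\qquad \langle c_m\rangle\ll m^{\ep-3/2}.
\]
We may write
\[
\sum_mc_m(t)m^{-s}=\exp(\Phi_t(1+s))H_t(s),
\]
where $H_t$ is an Euler product. In $\re s\ge-1/4$ its factors are $1+O(p^{-3/2})$ for $p\nmid qD(t)$, and $1+O(p^{-3/4})$ for the remaining $p$.

Suppose that $t$ is not exceptional in Condition \ref{c1}. Then the series continues holomorphically to $\re s\ge-\eta$, $|\im s|\le Y/2$, and is $O(Y^\ep)$ there. By Abel's theorem applied to $\Phi_t$, its value at $0$ is $\prod_{p\nmid q}w_p(t)$. Put $T=Y^{1/4}$, integrate the series against $\Gamma(s)T^s$ on $\re s=1$, and move the part $|\im s|\le Y/2$ of the contour to $\re s=-\eta$. We obtain
\begin{equation}\label{short}
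\prod_{p\nmid q}w_p(t)=\sum_{m\le Y^{1/2}}c_m(t)e^{-m/T}+O(Y^{\ep-\eta/4}).
\end{equation}

The sum on the right is $O(Y^\ep)$ for every $t$. So, with an acceptable error, we may replace the left hand side of the theorem by the total of this sum over all $t\in\cR$ with $t\equiv a\ (q)$. By \eqref{dav} with modulus $qm$,
\[
\sum_{t\in\cR,\ t\equiv a\,(q)}c_m(t)=q^{-r}\langle c_m\rangle\vol\cR+O(m^\ep Y^{b-1}).
\]
Finally, $\sum_{m\le Y^{1/2}}\langle c_m\rangle e^{-m/T}=\prod_{p\nmid q}\langle w_p\rangle+O(T^{\ep-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Take $g=\prod_jg_j$ and all $b_i=1$. Let $k_j$ be the field of constants of $\Q(t)[x]/(g_j)$, and put
\[
w_p(t)=\prod_j\bigl(\kappa_p(\co_{j,t})/\kappa_p(\co_{k_j})\bigr)^{z_j}.
\]
Let $\pi_j$ and $\pi_j^0$ be the permutation characters of $G$ on the roots of $g_j$ and on their $N$-orbits. The mean of $\pi_j$ over $\gamma N$ is $\pi_j^0(\gamma)$, so $\phi=\sum_jz_j(\pi_j-\pi_j^0)$ is balanced. Parts (1) and (2) of Definition \ref{adm} hold with this $\phi$, and part (3) follows from \eqref{bs}. Apply Theorem \ref{pre} with $q=1$ and multiply by $\prod_j\kappa_{k_j}^{z_j}$. By \eqref{bs} and Condition \ref{c1}, the non-generic points contribute $O(Y^{r-1/8+\ep})$.
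\end{proof}

\section{The filtering process}\label{filter}

We return to the space $V$. Fix $z_1,z_2\in\C$ and a finite set $S_0$ of primes containing those which ramify in $\kt$. For $p\in S_0$, let $\omega_p$ be any complex function on the isomorphism classes of \'etale $\Q_p$-algebras of degree $n$. For $p\notin S_0$ let $\omega_p=1$. Put
\[
w_p(A)=\omega_p(A)\Bigl(\frac{\ell(A)}{\ell(\Q_p)}\Bigr)^{z_1}\Bigl(\frac{\ell(A\otimes\kt)}{\ell(\Q_p\otimes\kt)}\Bigr)^{z_2}.
\]
The \emph{weight} of an $S_n$-field is
\begin{equation}\label{weight}
W(F)=\prod_pw_p(F\otimes\Q_p)=\kappa_F^{z_1}(\kappa_\Ft/\kappa_\kt)^{z_2}\prod_{p\in S_0}\omega_p(F\otimes\Q_p).
\end{equation}
By \eqref{bs} it is $O(|\Delta_F|^\ep)$. The weight $W=1$ is a special case.

\begin{defn}
The \emph{local zeta function} and the \emph{local density} at $p$ are
\begin{align*}
Z_p(s)&=\int_{V_{\Z_p}}w_p(A_f)\,i_p(f)^{-s}\,df=\sum_{j\ge0}\sigma_p(j)p^{-js},\\
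E_p&=(1-p^{-1})Z_p(-1).
\end{align*}
\end{defn}

By \eqref{jacp},
\begin{equation}\label{Ep}
E_p=(1-p^{-1})\sum_A\frac{|\Delta_A|_p\,w_p(A)}{\#\aut A}.
\end{equation}

Let $w_p^*(f)$ be obtained from the formula for $w_p(A)$ by omitting $\omega_p$ and replacing $A$ and $A\otimes\kt$ by $\Z_p[x]/(f)$ and $\Z_p[x]/(f)\otimes\co_\kt$. It depends only on $f$ modulo $p$. If $p\notin S_0$ and $i_p(f)=1$, then both rings are maximal orders and $w_p^*(f)=w_p(A_f)$.

Consider the family $g=f(x)(x^2-\Delta_\kt)$, for which $G=S_n\times\{\pm1\}$ and $N=S_n$. The system $(w_p^*)$ is admissible for this family, by \eqref{bs}. The class function is
\[
\phi(\gamma,\pm1)=(\operatorname{fix}(\gamma)-1)(z_1+z_2\pm z_2),
\]
where $\operatorname{fix}(\gamma)$ is the number of fixed points of $\gamma$.

Let $\beta_p$ be the integral of $w_p^*$ over the set $i_p(f)>1$. Then $\beta_p\ll p^{-2}$, and for $p\notin S_0$ we have, by \eqref{meanw},
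\begin{equation}\label{sig0}
\sigma_p(0)=\langle w_p^*\rangle-\beta_p=1+O(p^{-3/2}).
\end{equation}
We may therefore define $\sigma(m)=\prod_p\sigma_p(\ord_pm)$. The following condition will be verified in section \ref{local}.

\begin{cond}\label{c2}
For some $\delta_1\in(0,1/d)$, the Euler product
\[
\prod_p(1-p^{-s-2})Z_p(s)=\sum_mu(m)m^{-s}
\]
and its Dirichlet series converge absolutely for $\re s\ge-1-\delta_1$.
\end{cond}

Put $E=\prod_pE_p=\sum_mu(m)m$ and fix a real number $v\ge0$. For all $y>0$,
\[
\sum_{l\ge y}l^{-2-2v}=\frac{y^{-1-2v}}{1+2v}+O(y^{-1-2v-\delta_1}).
\]
Since $\sigma(m)=\sum_{el=m}u(e)l^{-2}$, we deduce that, for all $y>0$,
\begin{equation}\label{sigsum}
\sum_{m\ge y}\frac{\sigma(m)}{m^{2v}}=\frac{E\,y^{-1-2v}}{1+2v}+O(y^{-1-2v-\delta_1}),\qquad
\sum_{m\ge y}|\sigma(m)|\ll y^{-1}.
\end{equation}

\begin{prop}\label{index}
There is a constant $C$ such that, for every $m\ge1$ and every region $\cR\subseteq\cB(Y)$,
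\[
\sum_{f\in L\cap\cR,\ i(f)=m}W(F_f)=\sigma(m)\vol\cR+O(m^CY^{b-\delta}).
\]
\end{prop}

\begin{proof}
We may assume that $m\le Y$. By Condition \ref{c1}, we may restrict the sum to those $f$ which are generic for the above family. Let $S$ consist of $S_0$ and the primes dividing $m$. Put $\xi(f)=\prod_{p\in S}w_p(A_f)$ if $\ord_pi(f)=\ord_pm$ for all $p\in S$, and $\xi(f)=0$ otherwise. Our sum is then
\[
\sum_f\xi(f)\prod_{p\notin S}w_p^*(f)\sum_{e\mid i(f)}\mu(e),
\]
where $e$ is restricted to integers with no prime factor in $S$. For each $f$, both the weight and the number of divisors $e$ are $O(Y^\ep)$. By Theorem \ref{tail}, the terms with $e>T$ therefore contribute $O(Y^{b+\ep}(T^{-1/2}+Y^{-1/5}))$.

Fix a squarefree $e\le T$. By Lemma \ref{const}, the function $\xi(f)\prod_{p\mid e}w_p^*(f)$ and the condition $e\mid i(f)$ are defined modulo
\[
q=e^2\prod_{p\in S}p^{4\ord_pm+2c+1}\ll e^2m^{2c+5}.
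\]
We apply Theorem \ref{pre} to each of the $q^n$ residue classes. The coefficient of $\mu(e)$ is found to be
\[
\vol\cR\prod_{p\in S}\sigma_p(\ord_pm)\prod_{p\mid e}\beta_p\prod_{p\nmid q}\langle w_p^*\rangle+O(q^{n+2}Y^{b-\delta}).
\]
Extending the sum of the main terms to all $e$ costs $O(Y^{b+\ep}T^{\ep-1})$, and by \eqref{sig0} the extended sum is $\sigma(m)\vol\cR$. Now take $T$ to be a small power of $Y$.
\end{proof}

From now on $F$ runs over the $S_n$-fields of signature $(r_1,r_2)$. Define
\begin{align*}
\Sigma(Y,X)&=\sum_{|\Delta_F|\le X}W(F)\,\#\{\alpha\in\co_F/\Z\mid0<\|\alpha\|\le Y\},\\
\cM_v(Y,X)&=\frac{\sqrt n}{a_\infty}\int_{x\in A^0_\infty,\ \|x\|\le Y}|P(x)|^{v+1/2}\sum_{m\ge|P(x)/X|^{1/2}}\frac{\sigma(m)}{m^{2v}}\,dx .
\end{align*}
Note that $|P(x)|\le(2\|x\|)^{2d}$. In particular $|\Delta_F|\le(2\lambda(F))^{2d}$ and $\lambda(F)\ge1/2$.

\begin{prop}\label{pairs}
For all $X,Y>0$ we have $\Sigma(Y,X)=\cM_0(Y,X)+O(Y^{\nu-\delta})$.
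\end{prop}

\begin{proof}
For $Y\le1$ this is clear from the preceding remark and the bound $\cM_0\ll Y^\nu$. Let $Y>1$ and let $T$ be a small power of $Y$.

We first bound the number of polynomials of large index. For the weight $W=1$ we have $\sum_m\sigma(m)=\prod_pZ_p(0)=1$. Sum Proposition \ref{index} for this weight over $m\le T$, with the region $\cB(3nY)$, and subtract the result from the total number of integral points. By \eqref{sigsum},
\begin{equation}\label{large}
\#\{f\in L\cap\cB(3nY)\mid i(f)>T\}\ll Y^b/T .
\end{equation}

Now put
\[
\cR_m=\{f_{x+y}\mid x\in A_\infty^0,\ \|x\|\le Y,\ |P(x)|\le m^2X,\ 0\le y<\lceil Y\rceil\}.
\]
These sets lie in $\cB(3nY)$, and they are regions by the Tarski--Seidenberg theorem. Each class in $\co_F/\Z$ has exactly $\lceil Y\rceil$ representatives with $0\le\operatorname{Tr}\alpha/n<\lceil Y\rceil$. Therefore
\[
\lceil Y\rceil\,\Sigma(Y,X)=\sum_m\ \sum_{f\in L\cap\cR_m,\ i(f)=m}W(F_f).
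\]
We use Proposition \ref{index} for $m\le T$, and \eqref{large} and \eqref{sigsum} for $m>T$. The right hand side becomes $\sum_m\sigma(m)\vol\cR_m+O(Y^{b-\delta})$. By \eqref{jacinf} this sum is $\lceil Y\rceil\cM_0(Y,X)$, and $b=\nu+1$.
\end{proof}

\section{The mean value theorem}\label{final}

\begin{thm}\label{main}
Let $W$ be a weight of the form \eqref{weight} and let $v\ge0$. There exists $\delta>0$ such that, for all $Y\ge1$ and $0<X\le\infty$,
\[
\sum_{\substack{\lambda(F)\le Y\\ |\Delta_F|\le X}}W(F)|\Delta_F|^v
=\frac12\sum_{l\ge1}\mu(l)\,\cM_v(Y/l,X)+O\bigl(\min(X,Y^{2d})^v\,Y^{\nu-\delta}\bigr).
\]
\end{thm}

\begin{proof}
Suppose first that $v=0$. The sum $\sum_l\mu(l)\Sigma(Y/l,X)$ is the weighted number of primitive vectors of length at most $Y$ in the lattices $\co_F/\Z$. By Proposition \ref{pairs} it equals
\[
\sum_l\mu(l)\cM_0(Y/l,X)+O(Y^{\nu-\delta}).
\]
A field with $\lambda(F)\le Y$ has exactly two such vectors, unless $\co_F/\Z$ contains two independent vectors $\alpha,\beta$ of length at most $Y$.

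In that case, choose representatives all of whose conjugates are $O(Y)$. The expression of $\beta$ in the basis $1,\alpha,\dots,\alpha^{n-1}$ involves some $\alpha^j$ with $j\ge2$. Replacing $\alpha^j$ by $\beta$ gives a basis of $F$, consisting of integers, whose discriminant is $O(Y^{2d-2})$. So $|\Delta_F|\le X_0$ for some $X_0\ll Y^{2d-2}$. By \eqref{sigsum},
\[
\cM_0(Y,X_0)\ll Y^{n-1}X_0^{1/2}\ll Y^{\nu-1}.
\]
Proposition \ref{pairs} for the weight $1$ now shows that these fields have $O(Y^{\nu-\delta})$ short vectors in all. Their weights are $O(Y^\ep)$, and the case $v=0$ follows.

The general case follows by partial summation in $X$, since the sum and the main term are both constant for $X\ge(2Y)^{2d}$.
\end{proof}

Let $I(s)$ be the integral of $|P(x)|^s$ over the unit ball of $A_\infty^0$. Taking $X=\infty$ and using the homogeneity of $P$, we obtain the following.

\begin{cor}\label{cor1}
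We have
\[
\sum_{\lambda(F)\le Y}W(F)|\Delta_F|^v
=\frac{\sqrt n\,I(v+\frac12)}{2a_\infty\,\zeta(\nu+2dv)}\prod_pZ_p(2v)\cdot Y^{\nu+2dv}+O(Y^{\nu+2dv-\delta}).
\]
\end{cor}

\begin{cor}\label{cor2}
Put $M=Y^dX^{-1/2}$. If $M\ge1$ and $Y\ge1$, then
\[
\sum_{\substack{\lambda(F)\le Y\\ |\Delta_F|\le X}}W(F)|\Delta_F|^v
=\frac{Y^{n-1}X^{v+1/2}}{2v+1}\Bigl(\frac{\sqrt n\,I(0)}{2a_\infty\,\zeta(n-1)}\prod_pE_p+O(M^{-\delta}+MY^{-\delta})\Bigr).
\]
\end{cor}

\begin{proof}
The function $|P|^{1/2}$ is a product of the absolute values of $d$ non-zero linear forms, and $d\delta_1<1$. So $I(-\delta_1/2)<\infty$ by H\"older's inequality. Inserting \eqref{sigsum} in the definition of $\cM_v$ gives
\[
\cM_v(Y/l,X)=\frac{(Y/l)^{n-1}X^{v+1/2}}{2v+1}\Bigl(\frac{\sqrt n\,I(0)}{a_\infty}E+O(l^{d\delta_1}M^{-\delta_1})\Bigr).
\]
The error terms are summable over $l$ because $n-1-d\delta_1>1$. The error term of Theorem \ref{main} is $O(Y^{n-1}X^{v+1/2}MY^{-\delta})$.
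\end{proof}

Let us compare the case $W=1$, $v=0$ with Bhargava's conjecture \cite{Bha}, which says that the number of fields with $|\Delta_F|\le X$ is asymptotic to $EX/(2a_\infty)$. The lattice $\co_F/\Z$ has covolume $(|\Delta_F|/n)^{1/2}$. By Siegel's mean value theorem, a random lattice of this covolume has on average
\[
\frac{\sqrt n\,I(0)\,Y^{n-1}}{2\zeta(n-1)|\Delta_F|^{1/2}}
\]
pairs of opposite primitive vectors of length at most $Y$. Integrating this against the conjectured density gives exactly the main term of Corollary \ref{cor2}.

\begin{proof}[Proofs of Theorems \ref{t1}--\ref{t3}]
Let $r_2=0$, so that $a_\infty=n!$ and $h_FR_F=2^{1-n}\kappa_F\Delta_F^{1/2}$. Mehta's integral (see \cite{FW}), written in polar coordinates, gives
\[
I(s)=\frac{2^{-ds}\pi^{(n-1)/2}}{\Gamma(\frac{n+1}2+ds)}\prod_{j=2}^n\frac{\Gamma(1+js)}{\Gamma(1+s)} .
\]
Take $(z_1,z_2,v)=(1,0,\frac12)$ and all $\omega_p=1$. Then $Z_p(1)=Z'_p$ by \eqref{jacp}, and $E_p=E'_p$ by Proposition \ref{density} below. So Corollaries \ref{cor1} and \ref{cor2} give Theorems \ref{t1} and \ref{t3}.

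For Theorem \ref{t2} put $\omega_p(A)=|\Delta_A|_p|\Delta_{A\otimes\kt}|_p^{-1/2}$, which is $1$ unless $p$ ramifies in $\kt$. Then $|\Delta_\Ft|^{1/2}=\Delta_F\prod_p\omega_p(F\otimes\Q_p)$. Since $F$ is linearly disjoint from every abelian field, the roots of unity of $\Ft$ lie in $\kt$. The first formula is therefore Corollary \ref{cor1} with $(z_1,z_2,v)=(0,1,1)$.

Now let $n$ be odd and $\kt$ imaginary. If $\epsilon$ is a unit of $\Ft$, then $\epsilon/\bar\epsilon$ is a root of unity of $\kt$, and its $n$th power is $(\operatorname N_{\Ft/\kt}\epsilon)^2$. So $\epsilon/\bar\epsilon$ is the square of a root of unity of $\kt$. Thus the Hasse unit index is $1$ and $R_\Ft=2^{n-1}R_F$. The second formula is Corollary \ref{cor1} with $(z_1,z_2,v)=(-1,1,\frac12)$. In both cases the Euler product converges absolutely and has positive factors, so the constants are positive.
\end{proof}

\section{The local zeta functions and the local densities}\label{local}

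By Serre's mass formula (see \cite{Bha}), the sum of $|\Delta_K|_p/\#\aut K$ over the extensions $K/\Q_p$ with ramification index $e$ and residue degree $f$ is $p^{-f(e-1)}/f$. Let $\varphi$ be a function on \'etale algebras which is multiplicative over direct products and takes the value $\varphi_f$ on every field of residue degree $f$. Summing over algebras of all degrees, we get
\begin{equation}\label{mass}
\sum_A\frac{|\Delta_A|_p\,\varphi(A)}{\#\aut A}T^{\deg A}=\exp\Bigl(\sum_{e,f\ge1}\frac{\varphi_f}f\,p^{-f(e-1)}T^{ef}\Bigr).
\end{equation}
For $\varphi=1$ this is $\prod_e(1-p^{1-e}T^e)^{-1}$. So the total mass in degree $n$ is $1+p^{-1}+O(p^{-2})$.

\begin{prop}
Condition \ref{c2} holds.
\end{prop}

\begin{proof}
Write the measure of the set $i_p(f)=p^j$ as $p^{-j}\pi_j$. By \eqref{jacp},
\[
\pi_j=\sum_A\frac{|\Delta_A|_p}{\#\aut A}\vol\{x\in\co_A\mid i_p(f_x)=p^j\},
\]
and so $\sum_j\pi_j$ is the total mass. Together with Lemma \ref{const}(1), this gives
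\[
\sum_{j\ge1}\pi_j=p^{-1}+O(p^{-2}),\qquad\sum_{j\ge1}p^{-j}\pi_j=p^{-2}.
\]
Hence $\pi_1=p^{-1}+O(p^{-2})$, and $\pi_j\ll p^{-2}$ for $j\ge2$.

We also need decay in $j$. If $i_p(f_x)=p^j$, then $|\tau x-\tau'x|_p\le p^{-j/d}$ for two distinct homomorphisms $\tau,\tau':A\to\overline\Q_p$. For given $\tau,\tau'$ this inequality defines a subgroup of $\co_A$. The matrix of conjugates of a basis of $\co_A$ has integral entries and a determinant of absolute value at least $p^{-c/2}$. Therefore some basis element $x_0$ satisfies $|\tau x_0-\tau'x_0|_p\ge p^{-c/2}$, and the subgroup has index at least $p^{j/d-c/2}$. Thus $\pi_j\ll p^{c/2-j/d}$. A suitable geometric mean of the two bounds gives
\[
\pi_j\ll p^{-3/2-2\delta_1j}\qquad(j\ge2)
\]
for some $0<\delta_1<\min(1/d,1/8)$.

Since $w_p=1+O(p^{-1})$, we have $\sigma_p(1)=p^{-2}+O(p^{-3})$ and $\sigma_p(j)\ll p^{-j}\pi_j$. Write $(1-p^{-s-2})Z_p(s)=\sum_ju_p(j)p^{-js}$. These estimates and \eqref{sig0} show that
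\[
|u_p(0)-1|+\sum_{j\ge1}|u_p(j)|\,p^{j(1+\delta_1)}\ll p^{-3/2},
\]
which proves the proposition.
\end{proof}

\begin{prop}\label{density}
If $W(F)=\kappa_F$, then $E_p=E_p'$ for every $p$. If $W(F)=\kappa_\Ft/\kappa_\kt$, and $\chi=1$ or $-1$ according as $p$ is split or inert in $\kt$, then
\[
E_p=(1-p^{-1})^2(1-\chi p^{-1})\,[T^n]\prod_{e\ge1}\prod_{i,j\ge0}(1-\chi^jp^{1-e-i-j}T^e)^{-1}.
\]
\end{prop}

\begin{proof}
If $K$ has residue degree $f$, then $\ell(K)=\sum_{i\ge0}p^{-if}$ and $\ell(K\otimes\kt)=\sum_{i,j\ge0}(\chi^jp^{-i-j})^f$. Insert these in \eqref{mass}, sum over $f$ first, and use \eqref{Ep}.
\end{proof}

For $n=2$ these formulae give the Euler factors of \cite{GH} and, at the split and inert primes, of \cite{KY}, once the zeta values in those theorems are included. They also account for the factor $1-p^{-2}-p^{-3}+p^{-4}$, which Kable and Yukie observed to occur in both theorems. At an inert prime the weight $\kappa_\Ft/\kappa_\kt$ gives both unramified quadratic algebras the value $(1-p^{-2})^{-1}$. This is the average of the two values $(1\mp p^{-1})^{-1}$ given to them by $\kappa_F$.

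\section{Independent specializations}\label{indep}

We return to the notation of section \ref{prelim}. Two generic points $t,t'$ will be called \emph{independent} if the image of $(\rho_t,\rho_{t'})$ is the whole of $\Gamma=G\times_{G/N}G$. The next lemma is proved by a sieve, as in Cohen's form of Hilbert's irreducibility theorem \cite{Coh}.

\begin{lem}\label{dep}
The number of non-generic points in $\Z^r\cap\cB(Y)$ is $O(Y^{b-1/4})$. For each generic $t'\in\cB(Y)$, the number of generic $t\in\cB(Y)$ which are not independent of $t'$ is $O(Y^{b-1/4})$, uniformly in $t'$.
\end{lem}

\begin{proof}
Let $\cP$ be a set of $\gg Y^{1/3}/\log Y$ primes in $[\frac12Y^{1/3},Y^{1/3}]$. For $p\in\cP$ let $U_p\subseteq(\Z/p\Z)^r$ have density $\theta_p\gg1$. Expanding the square and using \eqref{dav}, we get
\[
\sum_{t\in\cB(Y)}\Bigl(\sum_{p\in\cP}(\mathbf 1_{U_p}(t)-\theta_p)\Bigr)^2\ll Y^b\bigl(\#\cP+(\#\cP)^2Y^{-1/3}\bigr).
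\]
So only $O(Y^{b-1/4})$ points lie in none of the $U_p$.

A proper subgroup of $G$ misses some conjugacy class. For each class, let $\cP$ consist of the primes whose Frobenius class in $G/N$ is the image of that class. Let $U_p$ consist of the $t$ with $p\nmid D(t)$ for which $\fr_{p,t}$ is that class. Then $\theta_p\gg1$ by \eqref{cheb}. A non-generic point lies in none of the $U_p$ for at least one class, and the first claim follows.

Let $t,t'$ be generic and not independent, and let $\Gamma'$ be the image of $(\rho_t,\rho_{t'})$. Put
\[
N_1=\{\gamma\mid(\gamma,1)\in\Gamma'\},\qquad N_2=\{\gamma\mid(1,\gamma)\in\Gamma'\}.
\]
These are normal subgroups of $G$ contained in $N$. Since $\#\Gamma'=\#G\cdot\#N_1$, we have $N_1\ne N$. For $p\nmid D(t)D(t')$,
\[
\fr_{p,t}\subseteq N_1\iff\fr_{p,t'}\subseteq N_2 .
\]
Fix $t'$, $N_1$ and $N_2$. Let $\cP$ consist of the primes which split completely in $k_0$ and do not divide $D(t')$. Let $U_p$ consist of the $t$ with $p\nmid D(t)$ for which the equivalence fails. Both $N_1$ and $N\setminus N_1$ are non-empty, so $\theta_p\gg1$ by \eqref{cheb}. The second claim follows.
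\end{proof}

\section{The estimate of the sums over primes}\label{zeros}

It remains to verify Condition \ref{c1}. We use the following result \cite[Theorem 2.3]{LS}.

\begin{thm}[Lemke Oliver--Smith]
Let $N$ be a normal subgroup of a finite group $G$. Every class function whose sum over each coset of $N$ is zero is a complex linear combination of characters $\operatorname{Ind}_H^G\psi$, where $\psi$ is a linear character of a subgroup $H$ and is non-trivial on $H\cap N$.
\end{thm}

So it suffices to treat one such character $\chi=\operatorname{Ind}_H^G\psi$. For generic $t$, the function $L(s,\chi\circ\rho_t)$ is the $L$-function of a non-trivial Hecke character of finite order, and so it is entire.

By Mackey's formula, $\chi|_N$ has no trivial constituent. Since $N\times1\subseteq\Gamma$, neither has the restriction of $\chi\boxtimes\bar\chi$ from $G\times G$ to $\Gamma$. By Mackey's formula again, this restriction is a sum of characters induced from linear characters, and these must be non-trivial. Thus, for independent $t,t'$, the Artin $L$-function of $(\chi\circ\rho_t)(\bar\chi\circ\rho_{t'})$ is a product of entire Hecke $L$-functions. The fields involved have bounded degree and are unramified outside $D(t)D(t')$. So all the conductors are $Y^{O(1)}$ for $t,t'\in\cB(Y)$.

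Let $0<\eta\le1/20$ be chosen later. Define a completely multiplicative function $a_t$ by
\[
a_t(p)=\begin{cases}\chi(\fr_{p,t})&\text{if $p\nmid D(t)$ and $p^\eta\ge\#G$,}\\0&\text{otherwise.}\end{cases}
\]
Then $|a_t(m)|\le m^\eta$. Put
\[
L_t(s)=\sum_ma_t(m)m^{-s},\qquad L_{t,t'}(s)=\sum_ma_t(m)\overline{a_{t'}(m)}m^{-s}.
\]
In $\re s\ge3/4$, these differ from the above Artin $L$-functions by Euler products with non-vanishing factors. The factors are $1+O(p^{-3/4})$ at the primes dividing $D(t)$, respectively $D(t)D(t')$, and $1+O(p^{-3/2})$ elsewhere. Hence, for generic $t$ and for independent $t,t'$, the two series are holomorphic in $\re s\ge3/4$. The convexity bound gives
\begin{equation}\label{convex}
L_t(s),\ L_{t,t'}(s)\ll(Y|s|)^C
\end{equation}
there, with an exponent $C\ge1$ which does not depend on $\eta$. We now take $\eta=1/(20000\,C)$.

\begin{prop}\label{zf}
For all but $O(Y^{b-1/8})$ generic $t\in\cB(Y)$, the function $L_t(s)$ has no zero with $\re s\ge1-\eta$ and $|\im s|\le Y$.
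\end{prop}

\begin{proof}
We use zero detection and the method of Hal\'asz and Montgomery. Call $t$ \emph{bad} if $L_t$ has such a zero $s_t$. Necessarily $\re s_t\le1$. Put $U=Y^{20C}$ and
\[
M_t(s)=\sum_{m\le U}\mu(m)a_t(m)m^{-s},\qquad \mu_U(m)=\sum_{e\mid m,\ e\le U}\mu(e).
\]
Then $\mu_U(1)=1$, $\mu_U(m)=0$ for $1<m\le U$, and
\[
\sum_m\frac{\mu_U(m)a_t(m)}{m^{s_t}}e^{-m/U^{10}}=\frac1{2\pi i}\int_{\re w=2}(L_tM_t)(s_t+w)\,\Gamma(w)\,U^{10w}\,dw .
\]
The pole at $w=0$ is cancelled by the zero. Move the contour to $\re w=3/4-\re s_t$, which lies in $[-1/4,-1/5]$. By \eqref{convex} and the bound $M_t\ll U$, the integral is $O(Y^{2C}U^{-1})=o(1)$. The terms with $m>U^{20}$ are negligible. So for one of $O(\log Y)$ values $Q\in[U,U^{20}]$,
\[
\Bigl|\sum_{Q<m\le2Q}\mu_U(m)e^{-m/U^{10}}a_t(m)m^{-s_t}\Bigr|\gg\frac1{\log Y}.
\]

Let $\cT$ be a set of pairwise independent bad points with the same $Q$. Fix a smooth function $\Psi\ge0$, compactly supported in $(0,\infty)$, with $\Psi\ge1$ on $[1,2]$. We sum the last inequality over $\cT$, remove the absolute values by inserting unimodular constants, and apply Cauchy's inequality in $m$. Since $\sum_{m\le2Q}\mu_U(m)^2\ll Q(\log Y)^3$, we obtain
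\[
(\#\cT)^2\ll Q(\log Y)^5\sum_{t,t'\in\cT}\Bigl|\sum_m\Psi(m/Q)\,a_t(m)\overline{a_{t'}(m)}\,m^{-s_t-\bar s_{t'}}\Bigr| .
\]
For $t=t'$ the inner sum is $O(Q^{4\eta-1})$. For $t\ne t'$ we express it by Mellin inversion in terms of $L_{t,t'}$ and move to the line where the argument of $L_{t,t'}$ has real part $3/4$. By \eqref{convex} it is $O(Y^{2C}Q^{2\eta-5/4})$. As $Q^{2\eta-1/4}\le U^{-3/20}=Y^{-3C}$, this gives
\[
(\#\cT)^2\ll(\log Y)^5\bigl(Q^{4\eta}\,\#\cT+Y^{-C}(\#\cT)^2\bigr).
\]
Now $Q^{4\eta}\le Y^{1600C\eta}=Y^{2/25}$. Summing over $Q$, we see that every set of pairwise independent bad points has $O(Y^{1/8})$ elements.

Choose a maximal such set. Every other bad point fails to be independent of one of its members. By Lemma \ref{dep}, there are $O(Y^{1/8}\cdot Y^{b-1/4})$ bad points in all.
\end{proof}

\begin{cor}
Condition \ref{c1} holds.
\end{cor}

\begin{proof}
By Lemma \ref{dep} and Proposition \ref{zf}, we may suppose that $t$ is generic and not bad. Consider circles with center $2+iy$, where $|y|\le Y/2$. In the disc of radius $1+\eta$, the function $\log L_t(s)$ is holomorphic, and its real part is at most $O(\log Y)$ by \eqref{convex}. It is bounded on the disc of radius $1/2$. The Borel--Carath\'eodory theorem shows that it is $O(\log Y)$ on the circle of radius $1+3\eta/4$. Hadamard's three circles theorem then shows that it is $O((\log Y)^\theta)$ on the disc of radius $1+\eta/2$, for some $\theta<1$.

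Hence $\log L_t(s)=o(\log Y)$ for $\re s\ge1-\eta/2$ and $|\im s|\le Y/2$. The difference between $\log L_t(s)$ and $\sum_{p\nmid D(t)}\chi(\fr_{p,t})p^{-s}$ is holomorphic and bounded in $\re s\ge3/4$. This proves the condition, with $\eta/2$ in place of $\eta$.
\end{proof}

\end{document}
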